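# Algebraic relations among the values of $p$-adic normal functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For almost all $p$, the $p$-adic logarithm of the Abel–Jacobi invariant of a family of cycles satisfies a given overdetermined system of algebraic equations at only finitely many integral points, away from a neighborhood of the subvarieties with smaller monodromy. The base may have any dimension, and no condition is put on the height, degree or ramification of the points. This applies in particular to the locus where the $p$-adic Abel–Jacobi class is torsion.

## Introduction

Let $S$ be a smooth geometrically connected variety of dimension $d$ over a number field $k\subset\mathbf C$. A family of homologically trivial cycles on a smooth projective family over $S$ defines an admissible normal function $\nu$, that is, an extension
$$0\to \mathbf H\to \mathbf H'\to\mathbf Q_S\to0$$
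with $\mathbf H$ of weight $-1$. Let $\mathcal L\subset\mathcal L'$ be the filtered de Rham bundles. Set $n=\operatorname{rank}\mathcal L$ and $h=\operatorname{rank}\mathcal L/F^0\mathcal L$. We assume that $\nu$ is *nondegenerate*: the connected algebraic monodromy group $G$ of $\mathbf H'$ contains all the translations by $\mathbf H$.

The zero locus of $\nu$ is algebraic. This was shown by Saito [22] and by Brosnan and Pearlstein when the divisor at infinity is smooth, and later in general, see [7], [23]. These theorems treat one multiple of $\nu$ at a time, whereas the Bloch–Beilinson conjectures, which motivated them, concern cycles modulo torsion. The locus where $\nu$ is torsion is expected not to be Zariski dense if $d<h$. This is known for abelian schemes by Masser and Zannier [20] and Gao and Habegger [15]. For the components of positive dimension in the general case, see [16], [18]. The difficulty lies in the isolated points.

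We study them in the $p$-adic realization, where Charles [8] asked for a counterpart of the algebraicity theorem. Let $\mathcal S$ be a model of $S$ over a ring of integers of $k$ with finitely many primes inverted. Let $v$ be a place of $k$ above $p$, let $K=k_v$, and let $C$ be the completion of $\bar K$. Denote by $\mathcal E\subset\mathcal L'$ the affine bundle of liftings of $1$. For almost all $v$, the Frobenius structure singles out a point $\sigma(s)\in\mathcal E_s$ for each $s\in\mathcal S(O_C)$, see (1.3). If $s$ is algebraic, its $p$-adic Abel–Jacobi class over $K(s)$ is torsion if and only if $\sigma(s)\in F^0\mathcal L'$. By analogy with the relative Manin–Mumford conjecture one expects

**Conjecture 1.** If $d<h$, the points $s$ with $\sigma(s)\in F^0\mathcal L'$ are not Zariski dense.

Since $\mathcal E\cap F^0\mathcal L'$ has dimension $d+n-h$, this is a special case of

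**Conjecture 2.** If $Y\subset\mathcal E$ is a closed subvariety over $k$ with $\dim Y<n$, the points $s$ with $\sigma(s)\in Y$ are not Zariski dense.

Call an irreducible subvariety of $S_{\mathbf C}$ *special* if it has positive dimension and the algebraic monodromy group of $\mathbf H'$ on it has dimension less than $\dim G$. Let $S'$ be the Zariski closure of the union of the special subvarieties. Our main result is

**Theorem 1.** *Let $Y\subset\mathcal E$ be a closed subvariety over $k$ with $\dim Y<n$. There is $\varepsilon>0$ such that, for almost all $v$, only finitely many $s\in\mathcal S(O_C)$ at distance at least $p^{-\varepsilon}$ from $S'$ satisfy $\sigma(s)\in Y$.*

This gives finiteness, which is more than the conjectures ask, but only away from $S'$. It does not prove the conjectures when $S'\neq\emptyset$, see (2.8). We have $S'\ne S$ in the following situation, which is the usual one for hypersurface sections of high degree.

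**Corollary 1.** *Assume that the monodromy of $\mathbf H$ is Zariski dense in the symplectic group, that $F^{-1}\mathcal L\ne\mathcal L$, and that the period map of $\mathbf H$ is generically immersive. Take $a$ families of cycles whose normal functions are linearly independent, where $1\le a\le h-d$. Then there is a dense open $U\subset S$ with the following property. For almost all $v$, the $a$ $p$-adic Abel–Jacobi classes are linearly independent over $\mathbf Q_p$ at all but finitely many $O_{\bar K}$-integral points of $U$.*

For curves $S'$ is empty, and we can also include the points of bad reduction.

**Corollary 2.** *Assume $d=1$ and $h\ge2$. For almost all $v$, the $p$-adic Abel–Jacobi class is torsion at only finitely many points of $S(\bar K)$.*

Theorem 1 is the combination of the next two assertions, where $Y$ is as in Theorem 1 and $\breve K$ is the completed maximal unramified extension of $K$.

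**Theorem 2.** *There is $\varepsilon>0$ such that the following holds for almost all $v$. If $s\in\mathcal S(O_{\bar K})$ is at distance at least $p^{-\varepsilon}$ from $S'$ and $\sigma(s)\in Y$, then all conjugates of $s$ over $\breve K$ lie within $p^{-\varepsilon}$ of $s$.*

**Theorem 3.** *For almost all $v$ and every $\rho<1$, only finitely many $s\in\mathcal S(O_{\bar K})\setminus S'$ with $\sigma(s)\in Y$ lie within $\rho$ of a point of $\mathcal S(O_{\breve K})$.*

Theorem 2 is deduced from the norm estimate in Theorem (2.1). We compare $s$ with its Teichmüller lifting $z$ to Fontaine's ring $A_{\inf}$, whose elements we view as functions of one variable $\xi$. A highly ramified $s$ then moves with $\xi$, while polynomials in $\sigma(z)$ behave as rational functions of $\xi$ of bounded degree. Letting $p$ tend to infinity, we get a contradiction with the Ax–Schanuel theorem.

The separate treatment of ramified and unramified points goes back to Coleman [9]. The proof of Theorem 3 adapts the use of Frobenius-stable subvarieties by Pink and Roessler [21]. Functional transcendence was applied to $p$-adic period maps by Lawrence and Venkatesh [19]. The closest earlier results that we know are those of Dogra [11] and Dogra and Saha [12] on $p$-adic approaches to unlikely intersections in tori and abelian varieties.

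Section 1 collects the facts that we quote. Section 2 contains the proofs.

## 1. Preliminaries

This section fixes the notation for Frobenius structures, monodromy torsors and period rings.

**1.1. Extensions of geometric origin.** The extension $\mathbf H'$ comes from the cohomology of the complement of the support of the cycle. We shrink $S$ so that this complement is also the complement of a relative normal crossing divisor in a smooth projective family. We allow finite direct sums for $\mathbf H$, as well as subobjects and quotients defined by algebraic correspondences. For instance, $\mathbf H$ may be the vanishing cohomology of hypersurface sections. Then $\mathbf H'$ has compatible Betti, de Rham and $p$-adic realizations.

For the proofs of Theorems 1–3 we may enlarge $k$, pass to a finite étale covering, and cover $S$ by finitely many open subsets. So we assume the following.

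- The Zariski closure of the monodromy group is connected.
- There is a base point $s_0\in S(k)$.
- $\mathcal S=\operatorname{Spec}R$, with étale coordinates $t_1,\dots,t_d\in R^\times$, and $\mathcal L'$ is free over $R$.

We discard the places ramified over $\mathbf Q$, and normalize $|p|=1/p$. The distance between two points of $\mathcal S(O_C)$ is $\max_{x\in R}|x(s)-x(s')|$. Inside a residue disk it can be computed with the $t_i$. The distance from $s$ to $S'$ is the maximum of $|x(s)|$ for $x$ in the ideal of $S'$.

**1.2. Frobenius structure.** Let $p^f$ be the order of the residue field of $K$. Let $\varphi$ be the lifting of Frobenius to the $v$-adic completion of $\mathcal S$ given by $t_i\mapsto t_i^{p^f}$. For almost all $v$ the following hold, see [5], [13], [17].

(i) $\mathcal L'$ is a convergent $F$-isocrystal, with Frobenius $\Phi:\varphi^*\mathcal L'\to\mathcal L'$ inducing the identity on $\mathcal L'/\mathcal L$.

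(ii) The matrices of $p^{c}\Phi$ and $p^{c}\Phi^{-1}$ are integral for some $c$ independent of $v$.

(iii) At each closed point of the special fiber, the Frobenius eigenvalues on $\mathcal L$ are Weil numbers of weight $-1$.

(iv) For $s\in\mathcal S(O_{\bar K})$, the $p$-adic realization of $\mathbf H'_s$ is crystalline. Its filtered module is the space of horizontal sections of $\mathcal L'$ on the residue disk of $s$, with the Hodge filtration at $s$.

**1.3. The section $\sigma$.** By (iii), each residue disk carries a unique horizontal section of $\mathcal E$ which is invariant under a power of Frobenius. These sections define $\sigma$. By uniqueness, $\sigma$ is Galois equivariant and $\Phi\varphi^*\sigma=\sigma$. By (iv), the extension of Galois representations at $s$ splits if and only if $\sigma(s)\in F^0\mathcal L'$. The class of $\sigma(s)$ in $\mathcal L'_s/F^0=\mathcal L_s/F^0$ is, up to sign, the Bloch–Kato logarithm of the extension.

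**1.4. The monodromy torsor.** The connection is regular. So we can identify $G$ with its differential Galois group at $s_0$, which is defined over $k$. In particular, special subvarieties make sense over every algebraically closed field $\Omega\supset k$, and $S'$ is defined over $k$. The radical of $G$ is unipotent [1], so $G$ has no nontrivial characters.

Let $P\subset\operatorname{Isom}(\mathcal L'_{s_0},\mathcal L')$ be the Zariski closure of the horizontal leaf through the identity. It is a $G$-torsor over $S$. Every $G$-submodule of a tensor space of $\mathcal L'_{s_0}$ defines a horizontal subbundle of the corresponding tensor bundle. Set $A=\mathcal E_{s_0}$. For $c\in A(\Omega)$, put
$$Y_c=\{q\in P_\Omega\mid qc\in Y\}.$$
Since $G$ is transitive on $A$, we have
$$\dim Y_c=\dim Y+\dim G-n<\dim G.\tag{1.4.1}$$

We spread out $G$ and $P$. Let $D_i$ be the horizontal lifting of $t_i\partial/\partial t_i$ to $P$. Denote by $q(u)$ the parallel transport of $q$ along $t_i\mapsto t_i(1+u_i)$. For a function $x$ on $P$,
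$$x(q(u))=\sum_{\alpha}\Bigl(\tbinom{D}{\alpha}x\Bigr)(q)\,u^\alpha .\tag{1.4.2}$$
If $x$ and $q$ are integral, the denominator of the coefficient of $u^\alpha$ divides $\alpha!$. Suppose $|u|\le p^{-\delta}$ with $\delta\ge p^{-1/2}$ and $p$ large. Then the terms with $|\alpha|<p$ have integral coefficients, and all other terms vanish modulo $p$.

**1.5. The Ax–Schanuel theorem.** We use it in the following form.

**Theorem** ([6], Theorem A; see also [3], Section 3). *Let $Z\subset P_\Omega\times\mathbf A^N_\Omega$ be a closed subvariety, and let $\mathcal F$ be a formal horizontal leaf of $P_\Omega$. Let $\mathcal V\subset Z\cap(\mathcal F\times\mathbf A^N)$ be an irreducible formal germ whose projection to $S$ is not constant. If the image of its center lies on no special subvariety, then*
$$\dim Z\ge\dim\mathcal V+\dim G.$$

The quoted theorem is stated for complex analytic germs, and it applies to the monodromy groups of admissible variations by [3]. To get the above form, enlarge $\mathcal V$ to a component of the intersection, embed a field of definition in $\mathbf C$, and use the base $S\times\mathbf A^N$.

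Together with (1.4.1), this gives

(1.5.1) *Over $S\setminus S'$, every horizontal section of $\mathcal E$ meets $Y$ in dimension zero.*

**1.6. Period rings.** Let $C^\flat$ be the tilt of $C$, let $A_{\inf}=W(O_{C^\flat})$, and let $\theta:A_{\inf}\to O_C$ be Fontaine's map. Its kernel is generated by $\xi=[p^\flat]-p$. Every $x\in A_{\inf}$ can be written as $\sum_j[c_j]\xi^j$ in such a way that
$$|x|_r=\max_j|c_j|r^j\qquad(0\le r\le1/p).$$
Here the $|\cdot|_r$ are multiplicative seminorms, depending continuously on $r$, with $|p|_r=1/p$ and $|x|_0=|\theta(x)|$. See [14] and [24], Section 5. We note that

(1.6.1) if $x\in A_{\inf}$ and one of $|x|_r$, $|\theta(x)|$ exceeds $1/p$, then they are equal.

For $r=1/p$ we get the Gauss norm
$$\Bigl\|\sum_j[a_j]p^j\Bigr\|=\max_j|a_j|p^{-j}.$$
Let $B$ be the completion of $A_{\inf}[1/p]$ for this norm. Its unit ball $B^\circ$ is the $p$-adic completion of $A_{\inf}[\xi/p]$. All the $|\cdot|_r$ extend to $B$.

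If $E/\breve K$ is finite with uniformizer $\pi$, then $\|\cdot\|$ has a unique extension to $B\otimes_{\breve K}E$. Indeed, the tensor product norm is the multiplicative Gauss norm for expansions $\sum[a_j]\pi^j$.

Let $B'\subset B^\circ$ be the ring of sums $\sum_{j\ge0}a_j(\xi^2/p)^j$ with $a_j\in A_{\inf}$. The Frobenius of $A_{\inf}$ sends $\xi$ to $\xi^p$ modulo $p$. Hence its $f$-th power $\varphi_B$, which is $K$-linear, satisfies
$$\varphi_B(B^\circ)\subset B'.\tag{1.6.2}$$

For $s\in\mathcal S(O_C)$, choose systems of $p$-power roots $t_i^\flat$ of the $t_i(s)$. There is a unique $z\in\mathcal S(A_{\inf})$ with $\theta(z)=s$ and $t_i(z)=[t_i^\flat]$. We call it a *Teichmüller lifting* of $s$. It satisfies $\varphi_B(z)=\varphi(z)$. So $\Phi$ defines a $\varphi_B$-linear operator on $\mathcal L'_z\otimes B$, which we also denote by $\Phi$. The power series giving $\sigma$ on the residue disk of $s$ converge at $z$, and
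$$\sigma(z)\in\mathcal L'_z\otimes B,\qquad\Phi\sigma(z)=\sigma(z).\tag{1.6.3}$$

**1.7. Example.** The mechanism is already visible for the Kummer extension on $\mathbf G_m$, although its weight is $-2$. Here $n=1$ and $\sigma=\log t$. Let $s$ be a primitive $p^m$-th root of unity with $m$ large. On a small disk around $\xi=0$, the function $\sigma(z)=\log[t^\flat]$ is almost linear in $\xi$, and $t(s)/t(z)=\exp(-\sigma(z))$. Thus a single ramified zero of $\sigma$ produces a transcendental arc. The example also shows why we require the strict inequality $\dim Y<n$.

## 2. Norm estimates

The proofs of Theorems 1–3 and of the corollaries occupy this section. The essential point in the following estimate is that $N$ depends neither on $p$ nor on $s$.

**2.1. Theorem.** *For each polynomial $F\in k[A]$ there is an integer $N$ such that the following holds for almost all $v$. Let $z$ be a Teichmüller lifting of a point of $\mathcal S(O_C)$. Let $q\in P(A_{\inf})$ be a point above $z$ whose reduction avoids a certain proper closed subset of the fiber of $P$ over $\bar{\mathbf F}_p$. If $x=F(q^{-1}\sigma(z))$ is nonzero, there are $e\in\mathbf Z$ and*
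$$g=\sum_{j=0}^{2N}[c_j]\xi^j\in A_{\inf},\qquad\|g\|\ge p^{-2N},$$
*such that*
$$|x-p^eg|_r\le p^{-1}|x|_r\qquad\text{for all }0<r\le1/p.\tag{2.1.1}$$

**2.2. Proof of Theorem (2.1).** The constants $c_1,c_2$ below are positive integers depending only on $F$ and the family.

**(a) A Frobenius equation with constant coefficients.** After homogenizing, $F$ is a linear form on $\operatorname{Sym}^m\mathcal L'_{s_0}$ for some $m$. Let $M$ be the $G$-module which it generates. The annihilator of $M$ defines a horizontal subbundle $\mathcal N\subset\operatorname{Sym}^m\mathcal L'$, say of rank $b$. Since $G$ has no characters, $\det\mathcal N$ has a horizontal generator $\omega$. For almost all $v$, the exterior product with $\omega$ identifies $\operatorname{Sym}^m\mathcal L'/\mathcal N$ integrally with a direct summand of $\bigwedge^{b+1}\operatorname{Sym}^m\mathcal L'$. Set
$$y=\sigma(z)^m\wedge\omega(z).$$

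Consider the horizontal sections of $\bigwedge^b\operatorname{Sym}^m\mathcal L'$ on the generic fiber of the $v$-adic completion of $\mathcal S$. They form a $K$-vector space of bounded dimension, on which $\Phi\varphi^*$ acts linearly. By (1.2)(ii), this operator and its inverse preserve the lattice of integral sections up to a bounded power of $p$. By the Cayley–Hamilton theorem,
$$\omega=\sum_{i\ge1}a_i(\Phi\varphi^*)^i\omega,$$
where the number of terms and the $\log_p|a_i|$ are bounded above independently of $v$. Using (1.6.3) we get
$$y=\sum_{i\ge1}a_i\Phi^iy.\tag{2.2.1}$$

**(b) Improvement of convergence.** Since $x\ne0$, we have $y\neq0$. Choose $l\in\mathbf Z$ with $p^{-l-1}<\|y\|\le p^{-l}$. The coordinates of $y$ lie in $p^lB^\circ$. By (2.2.1), (1.6.2) and (1.2)(ii), they lie in $p^{l-c_1}B'$.

Now $x$ is the value of the integral linear form $qF$ on $\sigma(z)^m$ modulo $\mathcal N$. Hence $x\in p^{l-c_1}B'$. For almost all $v$, the reductions of the $G$-translates of $F$ span the reduction of $M$. Moreover, the map from $A_{\inf}$ to the residue field of $\|\cdot\|$ factors through $\bar{\mathbf F}_p$. Therefore $\|x\|=\|y\|$ if the reduction of $q$ lies outside a proper closed subset.

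After multiplying $x$ by a power of $p$, we may thus assume
$$x\in B',\qquad\|x\|\ge p^{-c_2}.$$

**(c) Truncation.** Put $N=c_2+1$. Write $x=\sum_j a_j(\xi^2/p)^j$, and let $x'$ be the sum of the terms with $j<N$. Then
$$|x-x'|_r\le p^{-N}(pr)^{2N}.\tag{2.2.2}$$
In particular $\|x'\|=\|x\|$. The element $p^Nx'=\sum_j[c_j]\xi^j$ lies in $A_{\inf}$ and has Gauss norm at least $p^{1-2N}$. So this norm is attained by a term with $j<2N$, and hence
$$|x'|_r\ge p^{1-N}(pr)^{2N}.\tag{2.2.3}$$
Let $g$ be the sum of the terms of $p^Nx'$ with $j\le2N$. Then
$$|x'-p^{-N}g|_r\le p^Nr^{2N+1}\le p^{-N}(pr)^{2N}.$$
Together with (2.2.2) and (2.2.3), this proves (2.1.1). ∎

**2.3. Proof of Theorem 2.** Assume that the theorem is false. Then there are places $v$ with $p\to\infty$, points $s$ with $\sigma(s)\in Y$, and radii $\rho=p^{-\delta}$ with $\delta\in\mathbf Q$ and $\delta\to0$, such that

- $s$ is at distance more than $\rho$ from $S'$;
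- some conjugate of $s$ over $\breve K$ is at distance more than $\rho$ from $s$.

Increasing $\delta$, we may assume $p^{-1/2}\le\delta<1$. All objects below depend on the term of this sequence, which we omit from the notation.

Let $z$ be a Teichmüller lifting of $s$. Since $k[A]$ is countable and $G$ is connected, we can choose the points $q$ above $z$ so that Theorem (2.1) applies to each $F$ for almost all terms. Put $c=q^{-1}\sigma(z)\in A(B)$.

**(a) Choice of an absolute value.** Let $E/\breve K$ be a finite Galois extension over which $s$ is defined. Let $X$ be the compact space of multiplicative seminorms on $B\otimes_{\breve K}E$ extending one of the $|\cdot|_r$. Its quotient by $\operatorname{Gal}(E/\breve K)$ is $[0,1/p]$. So every connected component of $X$ maps onto this interval. Let $X^0$ be the component containing the point defined by $\theta$ and the inclusion $E\subset C$. Set
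$$u_i=t_i(s)/t_i(z)-1,\qquad X^1=\{\eta\in X^0\mid|u|_\eta<\rho\}.$$
This is a nonempty open subset of $X^0$.

The unique point of $X$ above $r=1/p$ is Galois invariant. If it belonged to $X^1$, all conjugates of $s$ would lie within $\rho$ of $s$. So $X^1\ne X^0$, and $X^1$ has a boundary point $\eta$. We have $|u|_\eta=\rho$, and moreover
$$|u-b|_\eta\ge\rho\qquad\text{for all }b\in A_{\inf}^d.\tag{2.3.1}$$
Indeed, otherwise $|u-b|<\rho$ at some point of $X^1$ near $\eta$. Then $|b|<\rho$ at that point, and so $|b|_\eta<\rho$ by (1.6.1). This would give $\eta\in X^1$.

Let $r$ be the radius below $\eta$. By (2.3.1) we have $r>0$, since $\theta$ is surjective. Let $L$ be the completed algebraic closure of the residue field of $\eta$. The map $A_{\inf}\to O_L$ induces $O_C/p\to O_L/p$ and an isometric embedding $C^\flat\to L^\flat$.

By (1.4.2), $q(u)$ is a point of $P(O_L)$ above $s$. Since $\sigma$ is horizontal on the residue disk, $q(u)c=\sigma(s)$. Thus
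$$q(u)\in Y_c.\tag{2.3.2}$$

**(b) Passage to residue characteristic zero.** Fix a nonprincipal ultrafilter on the sequence, and form the ultraproduct of the fields $L$. Consider the valuation ring of elements of absolute value at most $p^{o(1)}$. Its maximal ideal consists of the elements of absolute value at most $p^{-\gamma}$ for some fixed $\gamma>0$. We call these elements *negligible*.

Let $\Omega_L$ be the residue field. The same construction for the fields $C$ gives an algebraically closed field $\Omega\supset k$. The maps $O_C/p\to O_L/p$ embed $\Omega$ in $\Omega_L$.

Choose $a\in C^\flat$ with $r/2<|a|\le r$, and let $w\in\Omega_L$ be the residue of $\xi/[a]$. We claim:

(2.3.3) *The residue field of $k(c)$ is contained in $\Omega(w)$.*

Let $F(c)/F'(c)$ be a unit. By Theorem (2.1), it has the same residue as an element $p^eg/g'$. Here $g$ and $g'$ are polynomials in $\xi$ of degree at most $2N$ with Teichmüller coefficients, and $N$ is fixed. After division by suitable Teichmüller elements, $g$ and $g'$ become units whose residues lie in $\Omega[w]$. A Teichmüller element which is a unit has its residue in $\Omega$. So it remains to consider the unit
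$$(p/[p^\flat])^e=(1-\xi/[p^\flat])^e.$$
If $\xi/[p^\flat]$ is negligible, the residue is $1$. Otherwise $pr=p^{o(1)}$, so $|g|_r$ and $|g'|_r$ lie between $p^{-2N-1}$ and $1$. Then $e$ is bounded, and the residue lies in $\Omega(w)$. This proves (2.3.3).

In an extension of valued fields, the transcendence degree of the residue extension is at most that of the extension itself. By (1.4.1), (2.3.2) and (2.3.3), the residue of $q(u)$ has transcendence degree less than $\dim G$ over $\Omega(w)$. Hence its Zariski closure $Z\subset P_\Omega$ satisfies
$$\dim Z\le\dim G.\tag{2.3.4}$$
Choose finitely many equations for $Z$. After scaling, lift them to functions $F_i$ on $P$ with coefficients in $O_C$. These can be evaluated at $q(u)$ modulo $p$, and
$$|F_i(q(u))|\le p^{-\gamma}\tag{2.3.5}$$
for a fixed rational $\gamma\in(0,1)$.

**(c) Approximate solutions at any distance.** Put $q_0=\theta(q)\in P(O_C)$. By (1.4.2), the functions $b\mapsto F_i(q_0(b))$ on the ball $|b|\le\rho$ are given modulo $p$ by polynomials over
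$$O_C/p=O_{C^\flat}/p^\flat.$$
The same polynomials give $F_i(q(u))$ modulo $p$. Lift them to polynomials $F_i^\flat$ over $O_{C^\flat}$, and consider the $C^\flat$-affinoid domain
$$W=\{\,|b|\le\rho,\ \ |F_i^\flat(b)|\le p^{-\gamma}\text{ for all }i\,\}.$$

Lift $u$ modulo $p$ to $u^\flat\in O_{L^\flat}^d$. By (2.3.5), $u^\flat$ defines a point of the Berkovich space of $W$. Its connected component is affinoid, and so contains a $C^\flat$-point $b_0$. By (2.3.1), $|u^\flat-b_0|=\rho$. Hence the continuous function $|b-b_0|$ takes all values in $[0,\rho]$ on this component. Each value in $p^{\mathbf Q}$ is taken at a $C^\flat$-point, because the level set is a nonempty affinoid.

Reduce these points modulo $p^\flat$ and lift them to $O_C$. We get a point $q_1=q_0(b_0)\in P(O_C)$ with $|F_i(q_1)|\le p^{-\gamma}$ and with the following property.

(2.3.6) *For every $\rho'\in p^{\mathbf Q}\cap(1/p,\rho]$ there is $b\in O_C^d$ with $|b|=\rho'$ and $|F_i(q_1(b))|\le p^{-\gamma}$ for all $i$.*

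**(d) Conclusion.** The residue of $q_1$ is a point of $Z(\Omega)$. It does not lie above $S'$, since $q_1$ lies above a point within $\rho$ of $s$ and $\rho=p^{o(1)}$. By (2.3.4) and (1.5), the formal leaf through this point meets $Z$ in dimension zero.

So there is an integer $\mu$ such that every $b_j^\mu$ lies in the ideal of $\Omega[[b_1,\dots,b_d]]$ generated by the Taylor series of the equations of $Z$. Truncate these identities in degree $\mu$, and lift the finitely many coefficients which occur. They are bounded by some $\lambda=p^{o(1)}$ with $\lambda\ge1$, and the lifted identities hold up to negligible errors. Evaluating at the point $b$ of (2.3.6) gives
$$\rho'^{\,\mu}\le\lambda\max(p^{-\gamma'},\rho'^{\,\mu+1}),$$
where $\gamma'>0$ is fixed. Neither $\lambda$ nor $\gamma'$ depends on $\rho'$. We can choose $\rho'=p^{o(1)}$ with $\rho'\le\rho$ and $\rho'<1/\lambda$. Then the inequality fails. This proves Theorem 2. ∎

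**2.4. Proof of Theorem 3.** Fix $v$. We may assume $\rho\in p^{\mathbf Q}$ and $\rho\ge1/p$. Let $T\subset Y(\bar K)$ be the set of points $\sigma(s)$ with $s$ as in the theorem, and assume that $T$ is infinite. It is Galois stable. Choose $\tau\in\operatorname{Gal}(\bar K/K)$ lifting Frobenius. For the points $s$ in question, $\tau s$ lies within $\rho$ of $\varphi(s)$.

We work with rigid spaces over $K$, and embed $\mathcal E$ in the bundle $\mathbf P(\mathcal L')$ of lines. The map
$$\psi(s,x)=(\varphi(s),\Phi_s^{-1}x)$$
is an endomorphism of this bundle. It preserves $\mathcal E$, the horizontal leaves, and the graph of $\sigma$.

**(a) A piece of minimal rank.** By a *piece* we mean a smooth, Zariski locally closed subset $W$ of a $K$-affinoid, together with a morphism $g$ from that affinoid to $\mathbf P(\mathcal L')$, subject to two conditions:

- $g(W)\subset Y$;
- the differentials of $g|_W$ and of its composition with the projection to $S$ have constant rank.

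The *rank* of the piece is the rank of $g|_W$. By Noetherian induction, any Zariski locally closed subset of such an affinoid which maps into $Y$ is a finite union of pieces.

Since $\mathbf P(\mathcal L')$ is quasi-compact over our affinoid base, there is a piece $W$ for which $T\cap g(W)$ is infinite. Choose one of minimal rank $m$. Its map to $S$ has positive rank, since $T$ injects into $S(\bar K)$.

Let $W_1\subset W\times W$ be the set of pairs $(x,x')$ such that $g(x')$ is the parallel transport of $\psi g(x)$ over a distance at most $\rho$. This is Zariski locally closed in an affinoid. Decompose it into finitely many strata which are pieces for both projections. Their ranks are at most $m$. By minimality, a projection of rank less than $m$ reaches only finitely many points of $T$.

So we can choose $x\in W(\bar K)$ with $g(x)\in T$ such that no conjugate of $g(x)$ is among these points. Put $x_j=\tau^jx$. By (1.3), each pair $(x_j,x_{j+1})$ lies in $W_1$. Both projections have rank $m$ on the stratum which contains it.

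**(b) Invariance under Frobenius.** By the constant rank theorem, $g$ maps the formal germ of $W$ at $x_j$ onto a smooth germ $\mathcal V_j\subset Y$ of dimension $m$. Let $A_j$ be the affine space of horizontal sections of $\mathcal E$ on the residue disk below $g(x_j)$. Sending a point to the horizontal section through it gives a map $\mathcal V_j\to A_j$. By (1.5.1), this is a finite map of formal germs. Its image $\Lambda_j$ therefore has dimension $m$, and its center is $\sigma$.

The stratum of $W_1$ through $(x_j,x_{j+1})$ maps submersively onto both $\mathcal V_j$ and $\mathcal V_{j+1}$. Hence the affine isomorphism $\psi:A_j\to A_{j+1}$ carries $\Lambda_j$ onto $\Lambda_{j+1}$. Take $l>0$ with $x_l=x_0$. Then $\Lambda_0$ is stable under $\psi^l$.

**(c) Conclusion.** With $\sigma$ as origin, $A_0$ is a vector space and $\psi^l$ is the inverse of a power of the linear Frobenius of $\mathcal L$. By (1.2)(iii), its eigenvalues all have the same nonzero weight. So every multiplicative relation among them has total degree zero. It follows that the Zariski closure of the group generated by $\psi^l$ contains the homotheties. Applying this modulo each power of the maximal ideal, we see that the ideal of $\Lambda_0$ is homogeneous. Thus $\Lambda_0$ is the germ of an algebraic cone $\Lambda$ of dimension $m$.

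Choose a formal leaf $\mathcal F$ of $P$ at the point of $S$ below $g(x)$, and use it to identify $A_0$ with $A$. By (1.4.1), the variety
$$Z=\{(q,c)\in P\times\Lambda\mid qc\in Y\}$$
has dimension less than $m+\dim G$. On the other hand, $\mathcal V_0$ defines an $m$-dimensional germ in $Z\cap(\mathcal F\times\Lambda)$ with nonconstant projection to $S$. This contradicts (1.5), and Theorem 3 follows. ∎

**2.5. Proof of Theorem 1.** On each residue disk, the condition $\sigma(s)\in Y$ defines an analytic subset over a finite extension of $K$. By (1.5.1), its points outside $S'$ are isolated, and hence algebraic over $K$.

By Ax [2], an algebraic element whose conjugates over $\breve K$ lie within $\rho$ of it lies within $p^{p/(p-1)^2}\rho$ of $\breve K$. Take $\varepsilon$ as in Theorem 2, and take $p$ so large that $p/(p-1)^2<\varepsilon/2$. Then every point in question lies within $p^{-\varepsilon/2}$ of $\mathcal S(O_{\breve K})$. So Theorem 3 applies. ∎

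**2.6. Proof of Corollary 1.** The normal functions $\nu_1,\dots,\nu_a$ define an extension of $\mathbf Q_S$ by $\mathbf H^a$. Let $Y$ be the locus where the $a$ classes in $\mathcal L/F^0\mathcal L$ are linearly dependent. It has codimension $h-a+1>d$ in $\mathcal E$, so $\dim Y<an$. By Theorem 1 and (1.3), it is enough to show that this extension is nondegenerate and that $S'\ne S$.

Let $Z\subset S_{\mathbf C}$ be a subvariety on which $\mathbf H$ has full symplectic monodromy. The translations in the monodromy group of the extension on $Z$ form a rational subrepresentation of $\mathbf H^a$. If it is proper, some nonzero rational combination $\nu_\lambda$ of the $\nu_j$ has a flat splitting on $Z$. This splitting is unique. It lies in $F^0$ by the theorem of the fixed part [1], so $\nu_\lambda$ is torsion on $Z$. Taking $Z=S$, we get the nondegeneracy.

Since $F^{-1}\mathcal L\neq\mathcal L$, the Hodge structure on the symplectic Lie algebra has level at least $3$ in the sense of [4]. For a simple adjoint group of level at least $3$, the Hodge locus of positive period dimension is a proper algebraic subset by [4], Theorem 1.5. Let $S_1$ be its union with the locus where the period map is not immersive. By the normality of the monodromy group in the Mumford–Tate group [1], $\mathbf H$ has full monodromy on every subvariety of positive dimension not contained in $S_1$. So a special subvariety not contained in $S_1$ lies in the torsion locus of some $\nu_\lambda$. In particular, a very general point of $S$ lies on no special subvariety.

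Let $\mathcal L''$ be the extension of $\mathcal O_S^a$ by $\mathcal L$ defined by the $\nu_j$. Let $\Sigma\subset F^0\mathcal L''\setminus\mathcal L$ be the set of points at which the horizontal leaf meets $F^0\mathcal L''$ in positive dimension. It is Zariski closed, because the condition that the local intersection has length at least $j$ is closed for each $j$. Its image in $S$ contains all special subvarieties not contained in $S_1$, up to closure.

If this constructible image were dense, it would contain a very general point. Let $x\notin\mathcal L$ be the corresponding flat vector. The variety $\{q\in P\mid qx\in F^0\mathcal L''\}$ has dimension $d+\dim G-h<\dim G$, and it meets a leaf in positive dimension. This contradicts (1.5). Hence $S'\ne S$. ∎

**2.7. Proof of Corollary 2.** By Theorem 1, it remains to treat the residue disk of a point at infinity. After a finite covering we may assume that the family of (1.1) has semistable reduction there. Let $t$ be a local coordinate. The canonical extension is an exact tensor functor. So $\mathcal L'$, $P$, and the objects $\mathcal N$, $\omega$ of (2.2) extend across $t=0$.

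We use the logarithmic version of (1.2), see [13], Theorems 2.6′ and 6.2. For almost all $v$, the extended bundle is a logarithmic $F$-isocrystal satisfying (1.2)(ii). For $0<|t(s)|<1$, the Galois representation at $s$ is semistable. Its $(\varphi,N)$-module is the fiber at $t=0$, with $N$ a nonzero multiple of the residue, and its filtration is obtained by transport from $s$. The kernel of $N$ on the fiber of $\mathcal L$ has weights at most $-1$ by [10], Theorem 10.8.

Suppose that the extension splits at some $s$ in the disk. Then there is a Frobenius-invariant lifting of $1$ killed by $N$. It is unique by the bound on the weights. It extends to a horizontal section $\sigma$ on the whole disk, including $t=0$, and $\sigma(s)\in F^0\mathcal L'$ at every point where the extension splits. By (1.5.1), there are finitely many such points with $|t(s)|\le p^{-\varepsilon}$, for any $\varepsilon>0$.

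The arguments of (2.2) and (2.3) apply to this $\sigma$, with the point $t=0$ in the role of $S'$. Indeed, (1.4.2) involves only $t\,\partial/\partial t$, and $|t(z)|_r=|t(s)|$ for all $r$, so that $u=t(s)/t(z)-1$ is defined on $X$. We get $\varepsilon\in(0,1)$ such that, for almost all $v$, any splitting point with $p^{-\varepsilon}<|t(s)|<1$ satisfies
$$|t(s')/t(s)-1|\le p^{-\varepsilon}$$
for all its conjugates $s'$ over $\breve K$. For large $p$, Ax's estimate then gives $|t(s)|\in|\breve K^\times|=p^{\mathbf Z}$. This is impossible, and the corollary follows. ∎

**2.8. Remark.** The distance to $S'$ is used only in (2.3)(d). Near a special subvariety the limit arc can lie in a smaller torsor, and then (2.3.4) gives no contradiction. By Theorem 3 and (2.5), a counterexample to Conjecture 2 with $S'\ne S$ and $p$ large would consist, apart from a set which is not Zariski dense, of highly ramified points within $p^{-\varepsilon}$ of $S'$. To exclude these one would want Theorem (2.1) for analytic functions of $\sigma(z)$ instead of polynomials. We have not proved such an estimate.
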